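# Large-data global well-posedness for the three-dimensional irrotational Euler–plate system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional, incompressible, irrotational ideal fluid whose free surface is an undamped linear elastic plate. We prove that the Cauchy problem is globally well posed in the energy space $H^2(\mathbb R^2)\times L^2(\mathbb R^2)$, with no smallness or symmetry assumption, and that smooth solutions remain smooth for all time. The energy is critical for the geometry: it does not control the slope of the surface. We also construct global finite-energy weak solutions in the doubly periodic case.

## 1. Introduction

### 1.1 The system

The fluid fills $\Omega(t)=\{(x,y)\in\mathbb R^2\times\mathbb R: y<\eta(t,x)\}$ and has velocity $v=\nabla_{x,y}\Phi$. With gravity $g\ge0$, the equations are
$$
\begin{aligned}
&\Delta_{x,y}\Phi=0,\qquad \Phi_t+\tfrac12|v|^2+P+gy=0&&\text{in }\Omega(t),\\
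&\eta_t=v\cdot(-\nabla\eta,1),\qquad \eta_{tt}+\Delta^2\eta=P&&\text{on }y=\eta .
\end{aligned}\tag{1.1}
$$
Here $\nabla$, $\Delta$ and $\operatorname{div}$ act in $x$. Put $\psi=\Phi|_{y=\eta}$ and $J=\int_{-\infty}^\eta\Phi_y\nabla\Phi\,dy$. Then $\eta_t=G(\eta)\psi$, where $G$ is the Dirichlet-to-Neumann operator.

As in [AKT], harmonicity gives $\operatorname{div}J=(\frac12|v|^2-\Phi_y\eta_t)|_{y=\eta}$, so $P|_{y=\eta}=-\psi_t-\operatorname{div}J-g\eta$. In terms of the unknown $u=\psi+\eta_t$ of [AKT, ASY], the system becomes
$$
\eta_t=u-R_\eta u,\qquad u_t+\Delta^2\eta+g\eta+\operatorname{div}J=0,\qquad R_\eta=(1+G(\eta))^{-1}. \tag{1.2}
$$

We define these objects variationally. Let $z=y-\eta(x)$, $\Pi=\mathbb R^2\times(-\infty,0)$, $\bar\nabla=(\nabla,\partial_z)$ and $p=\nabla\eta$. Let $A(p)$ be the symmetric matrix of the quadratic form $(\zeta,\tau)\mapsto|\zeta-p\tau|^2+\tau^2$. Let $\mathcal H$ be the Hilbert space with squared norm $\|\bar\nabla\phi\|_{L^2(\Pi)}^2+\|\phi|_{z=0}\|_2^2$. Its traces lie in $H^{1/2}$.

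For $p\in L^\infty$ and $k\in L^2$, define $E_\eta k\in\mathcal H$ by
$$
\mathbf a(E_\eta k,\chi)=\langle k,\chi|_{z=0}\rangle\quad(\chi\in\mathcal H),\qquad
\mathbf a(\phi,\chi)=\int_\Pi A(p)\bar\nabla\phi\cdot\bar\nabla\chi+\int_{z=0}\phi\chi. \tag{1.3}
$$
Then $R_\eta k=E_\eta k|_{z=0}$. The operator $R_\eta$ is self-adjoint on $L^2$, and $0\le R_\eta\le1$. For $U=(\eta,u)$ we set
$$
\phi=E_\eta u,\qquad \psi=R_\eta u,\qquad v=(\nabla\phi-p\phi_z,\ \phi_z),\qquad J(U)=\int_{-\infty}^0\phi_z(\nabla\phi-p\phi_z)\,dz .
$$
In particular $\|J\|_1\le\|v\|_{L^2(\Pi)}^2\le\|u\|_2^2$. The energy is
$$
H(U)=\tfrac12\langle u,(1-R_\eta)u\rangle+\tfrac12\|\Delta\eta\|_2^2+\tfrac g2\|\eta\|_2^2 .
$$

### 1.2 Previous results

For a **two-dimensional** fluid, Alazard, Kukavica and Tuffaha [AKT] constructed global periodic weak solutions. They noted that their proof falls just short in three dimensions, where it would require replacing $\Delta^2$ by a higher power. Alazard, Shao and Yang [ASY] then proved global well-posedness in $H^2(\mathbb R)\times L^2(\mathbb R)$, with uniqueness in a Strichartz class and propagation of regularity. Wang and Yang [WY] treated a damped beam with more general low frequencies.

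For a **three-dimensional** fluid, Kukavica and Tuffaha [KT] and Aydın, Kukavica and Tuffaha [AyKT] proved local existence and uniqueness in a periodic channel, with vorticity allowed. The latter paper requires a fluid velocity in $H^{5/2+}$ and gives $(\eta,\eta_t)\in H^{4+}\times H^{2+}$. We know of no earlier large-data global existence result for (1.1), even for weak solutions.

### 1.3 Results

Write $B^s=B^s_{4,2}(\mathbb R^2)$ for the inhomogeneous Besov space, and set
$$
\mathcal E^s=H^{s+2}\times H^s,\qquad \mathcal B^s=\mathcal E^s\cap(B^{s+2}\times B^s),\qquad \mathcal S^s(I)=C(I;\mathcal E^s)\cap L^4(I;\mathcal B^s).
$$
If $U\in\mathcal B^0$, then $\nabla\eta\in C^{1/2}$, and $U\mapsto(\psi,J)\in L^2\times L^1$ is continuous on $\mathcal B^0$. Hence (1.2) makes sense in distributions for $U\in\mathcal S^0(I)$.

**Theorem 1.** *Let $U_0\in\mathcal E^0=H^2(\mathbb R^2)\times L^2(\mathbb R^2)$.*

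1. *System (1.2) has a global solution with $U(0)=U_0$ that lies in $\mathcal S^0([-T,T])$ for every $T$. It is unique in each of these spaces.*
2. *For every $s\ge0$ and $T>0$, the map $U_0\mapsto U$ is continuous from $\mathcal E^s$ to $\mathcal S^s([-T,T])$. In particular, all data $\eta_0,\psi_0\in H^\infty$ generate a global smooth solution of (1.1).*
3. *On bounded subsets of $\mathcal E^0$, this map is Lipschitz from the $\mathcal E^{-1}$ norm to the $\mathcal S^{-1}([-T,T])$ norm.*
4. *The energy $H$ extends continuously from $\mathcal B^0$ to $\mathcal E^0$ and is conserved.*

The initial surface need not be Lipschitz, but the surface is $C^{1,1/2}$ at almost every time.

We also settle the existence question left open in [AKT], in their periodic setting.

**Theorem 2.** *For every $U_0\in H^2(\mathbb T^2)\times L^2(\mathbb T^2)$, system (1.2) has a global distributional solution that is weakly continuous in $H^2\times L^2$ and satisfies $H(U(t))\le H(U_0)$.*

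The meaning of (1.3) for unbounded slopes is given in Section 7. We do not claim uniqueness or regularity on the torus.

### 1.4 Method

Two difficulties are absent for a two-dimensional fluid. First, the scaling $\eta\mapsto\lambda^{-1}\eta(\lambda^2t,\lambda x)$ preserves both the slope and the plate energy, and $H^2(\mathbb R^2)\not\subset W^{1,\infty}$. The energy therefore does not control the ellipticity of (1.3). Second, the principal symbol of $G(\eta)$ depends on $\nabla\eta$. Thus (1.2) is a Schrödinger equation with a large, rough, first-order perturbation.

For the first difficulty, we prove all elliptic estimates with constants polynomial in $\|\nabla\eta\|_\infty$. Such constants cost only an arbitrarily small power of a Strichartz norm.

For the second, the perturbation has a real symbol, which gives local smoothing without smallness. Its variable part is quadratic in $\nabla\eta$, so a maximal function estimate makes it integrable along lines. Together these facts give Strichartz estimates with no loss of derivatives.

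The pairing of local smoothing with maximal estimates comes from Kenig, Ponce and Vega [KPV]. Our parametrix is a variant of the paralinearization in [AM, ABZ].

## 2. Notation and the energy bound

The letters $N,L$ range over $1,2,4,\dots$. Fix a smooth radial function $0\le\vartheta\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $P_{\le N}=\vartheta(D/N)$, $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $f_N=P_Nf$. Then
$$
\|f\|_{B^s}^2=\sum_NN^{2s}\|f_N\|_4^2,\qquad H^{s+1/2}\subset B^s,\qquad B^0\subset L^4 .
$$
Let $Z^s=H^s+B^s_{4/3,2}$. This is the dual of $H^{-s}\cap B^{-s}$, and $L^{4/3}\subset Z^0$. Put $\mathcal Z=Z^1\times Z^{-1}$.

"Smooth" means $H^\infty$ in $x$. For smooth $U$, differentiating (1.3) shows that $\bar\nabla\phi\in H^\infty(\Pi)$. It also shows that $U\mapsto(\psi,J)$ is smooth, and Lipschitz on bounded sets, from $\mathcal E^{m+4}$ to $H^m\times H^m$.

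**Convention.** We consider states with $\|U\|_{\mathcal E^0}\le K$, where $K\ge1$, and write
$$
X_m=1+\|U\|_{\mathcal B^m},\qquad X=X_0 .
$$
Constants in $\lesssim$ may depend on $K$, $g$ and the integer $m\ge0$. We write
$$
a\lessapprox b\quad\text{if}\quad a\le C_\varepsilon X^\varepsilon b\ \text{ for every }\varepsilon>0,
$$
with the same dependence allowed in $C_\varepsilon$.

Since $\mathcal E^0\subset\mathcal B^{-1/2}$, interpolation gives $\|p\|_{B^{1/2+\varepsilon}}\lesssim X^{2\varepsilon}$ for $0<\varepsilon\le\frac12$. Consequently $M:=1+\|p\|_\infty$ satisfies $M^C\lessapprox1$ for every fixed $C$, and $\|\chi\|_{\mathcal H}^2\lessapprox\mathbf a(\chi,\chi)$. Interpolation also gives, for $0\le j\le m$,
$$
X_{m-j}\lesssim X_m^{1-\theta_j},\qquad X_jX_{m-j}\lesssim XX_m,\qquad \theta_j:=\frac{j}{m+1/2}<1. \tag{2.1}
$$

Call a smooth function $F(p)$ *admissible* if it and all its derivatives grow at most polynomially.

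**Lemma 2.1.** *For admissible $F$ and $|s|\le\frac12$, we have $\|F(p)-F(0)\|_{B^{m+1}}\lessapprox X_m$ and*
$$
\|F(p)f\|_{B^s}\lessapprox\|f\|_{B^s},\qquad
\|F(p)f\|_{B^{m+s}}\lessapprox\|f\|_{B^{m+s}}+X_m\|f\|_{B^s}.
$$

*Proof.* Put $c=F(p)-F(0)$. The standard composition estimate [BCD, Chapter 2] gives $\|c\|_{B^\sigma}\lesssim M^C\|p\|_{B^\sigma}$ for $\sigma>0$. Decompose $cf$ by frequencies.

The part where $c$ has low frequency is bounded using $\|c\|_\infty$. For the part where $f$ has low frequency, use $\|P_{\le N}f\|_\infty\lesssim_\varepsilon N^{1/2-s+\varepsilon}\|f\|_{B^s}$. The high–high part is bounded using $\|c\|_\infty$ when $m\ge1$. When $m=0$, Bernstein's inequality bounds its $N$-th block in $B^s$ by
$$
N^{s+1/2}\sum_{L\sim L'\gtrsim N}\|c_L\|_4\|f_{L'}\|_4\lesssim N^{-\varepsilon}\|c\|_{B^{1/2+\varepsilon}}\|f\|_{B^s}.\qquad\square
$$

Let $S$ be either the identity or $\vartheta(D/n)$ with $n\ge1$. These cutoffs are uniformly bounded on all our spaces, and all estimates below are uniform in $S$. Consider
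$$
\eta_t=u-\mathcal Ru,\qquad u_t+\Delta^2\eta+g\eta+S\operatorname{div}J(SU)=0,\qquad \mathcal R=SR_{S\eta}S. \tag{2.2}
$$

**Lemma 2.2.** *A smooth solution of (2.2) on $[0,T]$ satisfies $\sup_t\|U(t)\|_{\mathcal E^0}\le K$, where $K$ depends only on $T$ and a bound for $\|U(0)\|_{\mathcal E^0}$. If $S\ne1$, smooth data give global smooth solutions.*

*Proof.* By (1.3), the first variation of $\langle u,R_\eta u\rangle$ is $2\langle\psi,\delta u\rangle+2\int J\cdot\nabla\delta\eta$. Hence (2.2) is Hamiltonian and conserves
$$
H_S=\tfrac12\langle u,(1-\mathcal R)u\rangle+\tfrac12\|\Delta\eta\|_2^2+\tfrac g2\|\eta\|_2^2\le C\|U(0)\|_{\mathcal E^0}^2 .
$$
Let $p,\phi,\psi,v$ be associated with $SU$, and write $R=R_{S\eta}$. Since $0\le\mathcal R\le1$ and $0\le R\le 1$,
$$
\|\eta_t\|_2^2\le2H_S,\qquad \|v\|_{L^2(\Pi)}^2=\langle Su,(R-R^2)Su\rangle\le2H_S .
$$
Thus $\|\eta\|_{H^2}$ and $\|J(SU)\|_1$ are bounded on $[0,T]$. The equation for $u$ then bounds $\|P_1u\|_2$.

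For $N\ge2$, use $\nabla\phi=(v_1,v_2)+pv_3$ and Bernstein's inequality from $L^{4/3}$ to $L^2$. With absolute constants,
$$
\|\psi_N\|_2^2\le CN^{-1}\|P_N\nabla\phi\|_{L^2(\Pi)}\|\phi_z\|_{L^2(\Pi)}\le CN^{-1/2}(1+\|p\|_4)\|v\|_{L^2(\Pi)}^2. \tag{2.3}
$$
Since $u=\eta_t+S\psi$ and $\|p\|_4\le C\|\eta\|_{H^2}$, this bounds $\|u\|_2$.

If $S\ne1$, the nonlinear terms are Lipschitz on bounded sets from $\mathcal E^0$ to every $\mathcal E^m$. The linear plate equation generates a group on each $\mathcal E^m$. Picard iteration and the bound just proved give global existence. $\square$

## 3. A parametrix

In Sections 3 and 4 the state $U$ is smooth, and we drop the subscript $\eta$.

A *symbol of order $d$* is a smooth function $b(p,\xi)$, $\xi\ne0$, with
$$
|\partial_p^\alpha\partial_\xi^\beta b|\le C_{\alpha\beta}\langle p\rangle^{C_{\alpha\beta}}|\xi|^{d-|\beta|}.
$$
Fix $N$. Let $\check b(p,y)$ be the inverse Fourier transform of $b(p,N\xi)$ times a fixed radial annular cutoff equal to $1$ on $2^{-6}\le|\xi|\le2^6$. Define
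$$
T_bf(x)=T^N_bf(x)=\int c_b(x,y)f(x-y/N)\,dy,\qquad c_b(\cdot,y)=\vartheta(2^{10}D/N)\big[\check b(p(\cdot),y)\big].
$$
We apply $T_b$ to functions with spectrum in $2^{-6}N\le|\xi|\le2^6N$. It enlarges the spectrum by at most $2^{-9}N$. Without the smoothing in $x$, the formula gives the pseudodifferential operator $b(p(x),D)$.

**Lemma 3.1.** *For such $f$ and $b$ of order $d$,*
$$
|c_b|\lessapprox N^d\langle y\rangle^{-10},\qquad |c_b|\lesssim N^{d+1/2}\langle y\rangle^{-10},\qquad \|\nabla_xc_b(\cdot,y)\|_4\lessapprox N^dX\langle y\rangle^{-10}. \tag{3.1}
$$
*Moreover, $\|\mathcal Cf\|_2\lessapprox N^{d-1}X\|f\|_4$ when $\mathcal C$ is any of*
$$
T_b-b(p(x),D),\quad F(p)T_b-T_{Fb},\quad [q(D),T_b],\quad T_b^*-T_{\bar b},\quad N^{-1}[\partial_j,T_b].
$$
*Here $F$ is admissible and $q(\xi)$ has order zero.*

*Proof.* The function $\check b$ and its $p$-derivatives are $O(N^d\langle p\rangle^C\langle y\rangle^{-10})$, and $\|\nabla p\|_4\lesssim X$. This gives the first and third bounds. For the second, subtract $\check b(0,y)$, apply Bernstein's inequality from $L^4$ to $L^\infty$, and use $\||p|\langle p\rangle^C\|_4\le C(\|p\|_{H^1})$.

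The operator bounds follow from Hölder's inequality and
$$
\|c-\vartheta(2^{10}D/N)c\|_4\lesssim N^{-1}\|\nabla c\|_4,\qquad \|c(\cdot-a)-c\|_4\le|a|\,\|\nabla c\|_4 .
$$
For the commutator with $q(D)$, localize $q$ to $|\xi|\sim N$; its kernel then has first moment $O(N^{-1})$. For the adjoint, note that $T_b^*$ has the same form as $T_b$, with coefficient $c_{\bar b}(x-y/N,y)$. $\square$

The second bound in (3.1) depends only on $K$. This will be essential in Section 5.

Set
$$
\lambda=\sqrt{\langle p\rangle^2|\xi|^2-(p\cdot\xi)^2}\ \ge|\xi|,\qquad \mu=\frac{\lambda+ip\cdot\xi}{\langle p\rangle^2},\qquad \sigma=\frac{e^{\mu z}}{\lambda},\qquad \widetilde Ek=\sum_{N\ge2}T^N_\sigma k_N .
$$
Since $\operatorname{Re}\mu\ge|\xi|/\langle p\rangle^2$, the symbol $\sigma$ has order $-1$, and its bounds on $|\xi|\sim N$ carry an extra factor $\langle Nz\rangle^{-2}$. Therefore
$$
\|\bar\nabla T^N_\sigma k_N(z)\|_q\lessapprox\langle Nz\rangle^{-2}\|k_N\|_q\quad(q=2,4),\qquad \|\bar\nabla\widetilde Ek\|_{L^2_zB^{-1/2}}\lessapprox\|k\|_{B^{-1}}. \tag{3.2}
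$$

**Lemma 3.2.** *Put $a_N=N^{-1}\|k_N\|_{L^2\cap L^4}$. For $N\ge2$,*
$$
\|Ek_N-T^N_\sigma k_N\|_{\mathcal H}\lessapprox XN^{-1/2}a_N. \tag{3.3}
$$
*Consequently*
$$
\|(E-\widetilde E)k\|_{\mathcal H}\lessapprox X\sum_NN^{-1/2}a_N\lesssim X\|k\|_{H^{-1}\cap B^{-1}}. \tag{3.4}
$$
*For $N\ge32$,*
$$
N\|P_NRk-T^N_{1/\lambda}k_N\|_{L^2+L^{4/3}}\lessapprox X\sum_L\min(L/N,N/L)^{1/2}a_L. \tag{3.5}
$$

*Proof.* The vector symbol $b=A(p)(i\xi,\mu)\sigma$ has order zero. A direct computation gives $(i\xi,\mu)\cdot b=0$ and $b_3|_{z=0}=1$. By Lemma 3.1 and integration in $z$,
$$
\|A\bar\nabla T_\sigma k_N-T_bk_N\|_{L^2(\Pi)}+N^{-1}\|\bar\nabla\cdot T_bk_N\|_{L^2(\Pi)}\lessapprox XN^{-3/2}\|k_N\|_4 .
$$
Integration by parts gives
$$
\int_\Pi T_bk_N\cdot\bar\nabla\chi=\langle k_N,\chi|_{z=0}\rangle-\int_\Pi(\bar\nabla\cdot T_bk_N)\chi .
$$
The last integral sees only the frequencies of $\chi$ comparable to $N$. That part of $\chi$ has $L^2(\Pi)$ norm $O(N^{-1}\|\chi\|_{\mathcal H})$. The boundary term in $\mathbf a(T_\sigma k_N,\chi)$ is $\lessapprox N^{-3/2}\|k_N\|_2\|\chi\|_{\mathcal H}$. Coercivity now proves (3.3). Summing, and using $\|Ek_1\|_{\mathcal H}\lessapprox\|k_1\|_2$, gives (3.4).

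Taking traces in (3.3), we obtain
$$
\|Rk_L-T^L_{1/\lambda}k_L\|_{H^{1/2}}\lessapprox XL^{-1/2}a_L .
$$
For $L>16N$ we have $P_NT^L_{1/\lambda}k_L=0$, so these $L$ contribute as claimed in (3.5). For $N/16\le L\le16N$, Lemma 3.1 also lets us replace $P_NT^L_{1/\lambda}k_L$ by $T^N_{1/\lambda}P_Nk_L$. These terms sum to $T^N_{1/\lambda}k_N$.

For $L<N/16$, use the symmetry of $R$ and disjointness of spectra. For a test function $f$,
$$
|\langle P_NRk_L,f\rangle|=|\langle k_L,Rf_N-T^N_{1/\lambda}f_N\rangle|\lessapprox L^{1/2}a_L\,XN^{-3/2}\|f\|_{L^2\cap L^4}.\qquad\square
$$

Let $\mathcal Y=L^2_zB^{1/2}\cap L^\infty_zB^0$.

**Lemma 3.3.** *For a function $b(x)$ and a vector field $V(x,z)$,*
$$
\Big|\int_\Pi bV\cdot\bar\nabla\widetilde Ek\Big|\lessapprox\|b\|_{B^0}\|V\|_{\mathcal Y}\|k\|_{H^{-1}}. \tag{3.6}
$$
*If $\varphi\in\mathcal H$ satisfies $\mathbf a(\varphi,\chi)=\int_\Pi bV\cdot\bar\nabla\chi$ for all $\chi\in\mathcal H$, then $\varphi|_{z=0}=f'+f''$ with*
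$$
\|f'\|_{H^1}\lessapprox\|b\|_{B^0}\|V\|_{\mathcal Y},\qquad \|f''\|_{Z^1}\lessapprox X\|b\|_4\|V\|_{L^2_zL^4}. \tag{3.7}
$$

*Proof.* In the $N$-th term of (3.6), split $V$ into its blocks with $L\le N/64$ and those with $L>N/64$. The first part interacts only with frequencies of $b$ comparable to $N$. By (3.2), the $N$-th term is
$$
\lessapprox N^{-1}\|k_N\|_2\Big(\|V\|_{L^\infty_zL^4}\sum_{L\sim N}\|b_L\|_4+\|b\|_4\sum_{L>N/64}(N/L)^{1/2}\,L^{1/2}\|V_L\|_{L^2_zL^4}\Big).
$$
Cauchy–Schwarz and Schur's test give (3.6).

Next, $\langle\varphi|_{z=0},k\rangle=\mathbf a(\varphi,Ek)=\int_\Pi bV\cdot\bar\nabla Ek$. Split $E=\widetilde E+(E-\widetilde E)$, and apply (3.6), (3.4) and duality. $\square$

## 4. Nonlinear estimates

All multi-indices below refer to $x$. Define
$$
\Gamma_j=\|\bar\nabla\phi\|_{L^2_zW^{j,4}},\qquad y_m=\|\bar\nabla\phi\|_{L^2_zB^{m+1/2}},\qquad Y_m=y_m+\|\bar\nabla\phi\|_{L^\infty_zB^m},
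$$
$$
\mathfrak r_m=\sum_{1\le|\alpha|\le m+1}\|\partial^\alpha\phi-\widetilde E\partial^\alpha u\|_{\mathcal H}.
$$
These quantities are finite because $U$ is smooth.

**Lemma 4.1.** *We have $\Gamma_0\lessapprox1$ and $Y_0\lessapprox X$. For $0\le j\le m$,*
$$
Y_m+\mathfrak r_m\lessapprox XX_m,\qquad \Gamma_j\lessapprox(XX_m)^{\theta_j}.
$$

*Proof.* **Step 1: vertical regularity.** Applying the fundamental theorem of calculus to each dyadic block gives
$$
\|f\|_{L^\infty_zB^m}\lesssim\|f\|_{L^2_zB^{m+1/2}}+\|f_z\|_{L^2_zB^{m-1/2}} .
$$
Use this for $\nabla\phi$ and for $q=\langle p\rangle^2\phi_z-p\cdot\nabla\phi$, which satisfy
$$
\partial_z\nabla\phi=\nabla\phi_z,\qquad q_z=-\operatorname{div}(\nabla\phi-p\phi_z).
$$
Since $\phi_z=(q+p\cdot\nabla\phi)/\langle p\rangle^2$, Lemma 2.1 yields
$$
Y_0\lessapprox y_0,\qquad Y_m\lessapprox y_m+X_my_0. \tag{4.1}
$$

**Step 2: horizontal derivatives.** Differentiating (1.3) gives
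$$
\mathbf a(\partial^\alpha\phi-E\partial^\alpha u,\chi)=-\sum_{0\ne\beta\le\alpha}\binom\alpha\beta\int_\Pi(\partial^\beta A)\,\partial^{\alpha-\beta}\bar\nabla\phi\cdot\bar\nabla\chi. \tag{4.2}
$$
Use coercivity and (3.4), and then (3.2) and $L^2\subset B^{-1/2}$. We obtain
$$
\mathfrak r_m\lessapprox XX_m+\sum_{j=0}^mX_{m-j}\Gamma_j,\qquad y_m\lessapprox X_m+\mathfrak r_m. \tag{4.3}
$$
For $m=0$ we can do better. When $k=\partial_iu$, Bernstein's inequality bounds the sum in (3.4) by $C\sum_N\min(K,N^{-1/2}X)\lessapprox1$. Hence
$$
Y_0\lessapprox X(1+\Gamma_0). \tag{4.4}
$$

**Step 3: a Rellich identity** (compare [AA]). In the physical domain $\Omega$, the field $|v|^2e_3-2v_3v$ is divergence free. Also $v\cdot(-p,1)=(1-R)u$ on the surface. Therefore
$$
\int_{z=0}|v|^2dx=2\int_{z=0}v_3\,(1-R)u\,dx,\qquad\text{so}\qquad \|v|_{z=0}\|_2\le2\|u\|_2 .
$$
The divergence and curl of $\mathbf 1_\Omega v\in L^2(\mathbb R^3)$ are measures on the surface, bounded by $CM|v|\,dx$. The Biot–Savart formula therefore gives, in flattened coordinates,
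$$
|v(x,z)|\lesssim M^3\int\frac{|v(x',0)|}{(|x-x'|+|z|)^2}\,dx' .
$$
By Young's inequality, $\|\bar\nabla\phi(z)\|_4\lessapprox|z|^{-1/2}$.

For $z<-1$, the mean value property on balls of radius $c/M$ bounds both $\|v(z)\|_2$ and $\|v(z)\|_\infty$ by $CM^C\|v\|_{L^2(|z'-z|<1/2)}$. The region $z<-1$ thus contributes $\lessapprox1$ to $\Gamma_0$.

Splitting the remaining region at $z=-\delta$, we get
$$
\Gamma_0\lessapprox(1+|\log\delta|)^{1/2}+\delta^{1/2}Y_0 .
$$
Choose $\delta=(2+Y_0)^{-2}$, so that $\Gamma_0\lessapprox\log^{1/2}(2+Y_0)$. By (4.4), $Y_0$ is bounded by a fixed power of $X$. It follows that $\Gamma_0\lessapprox1$ and $Y_0\lessapprox X$.

**Step 4: conclusion.** Interpolation gives $\Gamma_j\lesssim\Gamma_0^{1-\theta_j}y_m^{\theta_j}$. By (2.1) and (4.3),
$$
y_m+\mathfrak r_m\lessapprox XX_m+\sum_{j=0}^mX_m^{1-\theta_j}y_m^{\theta_j}.
$$
Since $\theta_j<1$, Young's inequality gives $y_m+\mathfrak r_m\lessapprox XX_m$. Now use (4.1). $\square$

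**Proposition 4.2 (derivatives).** *If $|\alpha|=m+1$, then*
$$
(\partial^\alpha\psi-R\partial^\alpha u,\ \operatorname{div}\partial^\alpha J)=f'+f'',\qquad \|f'\|_{\mathcal E^{-1}}\lessapprox X^2X_m,\qquad \|f''\|_{\mathcal Z}\lessapprox X^{1+\theta_m}X_m .
$$

*Proof.* For the first component, apply (3.7) to each term of (4.2). With $j=|\alpha-\beta|$, the two resulting bounds are
$$
X_{m-j}Y_j\lessapprox X^2X_m,\qquad XX_{m-j}\Gamma_j\lessapprox X^{1+\theta_j}X_m .
$$

For the second, write $J=\int Q(\bar\nabla\phi,\bar\nabla\phi)\,dz$, where $Q$ is a symmetric bilinear map that is affine in $p$. Then $\partial^\alpha J$ is a sum of terms
$$
\int(\partial^\beta Q)(\partial^\gamma\bar\nabla\phi,\partial^\delta\bar\nabla\phi)\,dz,\qquad \beta+\gamma+\delta=\alpha .
$$
There are three cases.

* *$\gamma=\alpha$ or $\delta=\alpha$.* Write $\partial^\alpha\phi$ as $\widetilde E\partial^\alpha u$ plus a remainder. By (3.6), Lemma 2.1 and duality, the $Z^0$ norm is $\lessapprox Y_0\|u\|_{H^m}+\Gamma_0\mathfrak r_m\lessapprox XX_m$.
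* *$\beta\ne0$.* Put $j=|\gamma|+|\delta|\le m$. The $L^{4/3}$ norm is $\lesssim X_{m-j}\Gamma_{|\gamma|}\Gamma_{|\delta|}\lessapprox X_m^{1-\theta_j}(XX_m)^{\theta_j}\le XX_m$.
* *$\beta=0$ and $1\le|\gamma|,|\delta|\le m$.* For $1\le i\le m$ we have $\Gamma_i\lesssim y_0^{1-\tau}y_m^\tau$ with $\tau=(i-\frac12)/m$. The two values of $\tau$ sum to $1$. The $L^2$ norm is therefore $\lessapprox\Gamma_{|\gamma|}\Gamma_{|\delta|}\lesssim y_0y_m\lessapprox X^2X_m$. $\square$

**Proposition 4.3 (differences).** *Let $U_1,U_2\in\mathcal B^0$ have $\mathcal E^0$ norms at most $K$. Put $X=1+\|U_1\|_{\mathcal B^0}+\|U_2\|_{\mathcal B^0}$ and $(h,k)=U_1-U_2$. Then*
$$
\big\|\big(R_{\eta_1}u_2-R_{\eta_2}u_2,\ \operatorname{div}(J(U_1)-J(U_2))\big)\big\|_{\mathcal Z}\lessapprox X\|(h,k)\|_{\mathcal B^{-1}}.
$$

*Proof.* By density we may assume that both states are smooth. In this proof, subscripts label the two states. Put $\nu=\|(h,k)\|_{\mathcal B^{-1}}$. Lemma 2.1 gives $\|A_1-A_2\|_{B^0}\lessapprox\nu$. The function $\varphi=(E_1-E_2)u_2$ satisfies
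$$
\mathbf a_1(\varphi,\chi)=-\int_\Pi(A_1-A_2)\bar\nabla\phi_2\cdot\bar\nabla\chi .
$$
Thus (3.7) and Lemma 4.1 bound the first component. Coercivity also gives $\|\varphi\|_{\mathcal H}\lessapprox\nu$.

By (3.4), $\phi_1-\phi_2=E_1k+\varphi=\widetilde E_1k+e$, where $\|e\|_{\mathcal H}\lessapprox X\nu$. Hence
$$
J(U_1)-J(U_2)=\int Q_1\big(\bar\nabla(\phi_1+\phi_2),\bar\nabla\widetilde E_1k+\bar\nabla e\big)dz+\int(Q_1-Q_2)(\bar\nabla\phi_2,\bar\nabla\phi_2)\,dz .
$$
The term containing $\widetilde E_1k$ is $\lessapprox X\nu$ in $Z^0$, by (3.6) and $Y_0\lessapprox X$. The other terms are $\lessapprox X\nu$ in $L^{4/3}$, by Hölder's inequality and $\Gamma_0\lessapprox1$. $\square$

## 5. Strichartz estimates without loss

Let $I=[t_0,t_0+T]$ with $T\le1$. Define
$$
\mathcal N=L^1(I;\mathcal E^{-1})+L^{4/3}(I;\mathcal Z),\qquad \|f\|_{\mathcal M}=\|f\|_{L^2_{x_1}L^\infty_{t,x_2}}+\|f\|_{L^2_{x_2}L^\infty_{t,x_1}} .
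$$

**Proposition 5.1.** *Let $U$ be a smooth solution on $I$ of one of the systems (2.2), with $\|U(t)\|_{\mathcal E^0}\le K$. Let $X(t)\ge1+\|U(t)\|_{\mathcal B^0}$, and assume*
$$
\|P_L\nabla\eta\|_{\mathcal M}\le\kappa L^{-1/32}\quad\text{for all }L. \tag{5.1}
$$
*Let $\mathcal R=SR_{S\eta}S$, where $S$ is any of our cutoffs, not necessarily the one in the equation for $U$.*

*There are $N_0(K)$ and $c(K,\kappa)>0$ such that, if $T^{1/8}\|X\|_{L^4(I)}^{3/2}\le c$, every real solution $\mathbf h=(h,k)\in\mathcal S^0(I)$ of*
$$
h_t=k-\mathcal Rk+f^{(1)},\qquad k_t=-\Delta^2h+f^{(2)} \tag{5.2}
$$
*satisfies*
$$
\|\mathbf h\|_{\mathcal S^{-1}}+\sup_{N\ge N_0}N^{1/16}\|h_N\|_{\mathcal M}\le C(K,\kappa)\big(\|\mathbf h(t_0)\|_{\mathcal E^{-1}}+\|f\|_{\mathcal N}\big). \tag{5.3}
$$

*Proof.* Here $p=\nabla S\eta$. We shall bound the left side of (5.3) by $C(K,\kappa)\mathfrak D$, where
$$
\mathfrak D=\|\mathbf h(t_0)\|_{\mathcal E^{-1}}+\|f\|_{\mathcal N}+\big\|X^{3/2}\|\mathbf h\|_{\mathcal B^{-1}}\big\|_{L^{4/3}(I)}.
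$$
This suffices, because the last term is at most $T^{1/8}\|X\|_{L^4}^{3/2}\|\mathbf h\|_{\mathcal S^{-1}}$ and can be absorbed.

For frequencies $N<N_0$, integrate (5.2) in time and use (3.4) and Bernstein's inequality. From now on $N\ge N_0$.

**Step 1: reduction to a Schrödinger equation.** Let $r=S(\xi)^2/\lambda$, a real symbol of order $-1$ that is even in $\xi$ and in $p$. By (3.5), Lemma 3.1 and Schur's test,
$$
P_N\mathcal Rk=T_rk_N+e_N,\qquad \Big(\sum_{N\ge N_0}N^2\|e_N\|^2_{L^2+L^{4/3}}\Big)^{1/2}\lessapprox X\|\mathbf h\|_{\mathcal B^{-1}}.
$$
Set
$$
W=-\Delta h_N+i(1-\tfrac12T_r)k_N .
$$
The operator $T_r$ preserves real functions. By the second bound in (3.1), its norm on each $L^q$ is $\lesssim N^{-1/2}$. For $N_0(K)$ large we therefore have
$$
\|W\|_q\sim N^2\|h_N\|_q+\|k_N\|_q\qquad(q=2,4). \tag{5.4}
$$
A computation gives
$$
W_t=i\Delta W+iT_aW+F,\qquad a=\tfrac12|\xi|^2r,
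$$
where
$$
F=\big(\tfrac12[\Delta,T_r]+\tfrac14T_r\Delta T_r-\tfrac i2\partial_tT_r\big)k_N-\Delta(f^{(1)}_N-e_N)+i(1-\tfrac12T_r)f^{(2)}_N .
$$

We claim that the first term of $F$ is $\lessapprox X\|k_N\|_{L^2\cap L^4}$ in $L^2$. Lemma 3.1 covers everything except $\partial_tT_r$. By (2.2), $\|\eta_t\|_2\le K$ and $\|\eta_t\|_4\lesssim\|u\|_4+\|\mathcal Ru\|_{H^{1/2}}\lessapprox X$, where $\mathcal R$ here is the operator in the equation for $U$. Moreover,
$$
\partial_t[\check r(p,y)]=\operatorname{div}\big(\nabla_p\check r\ S\eta_t\big)-\big(\operatorname{div}[\nabla_p\check r(p,y)]\big)S\eta_t .
$$
The expression inside the first divergence is $\lessapprox N^{-1}X\langle y\rangle^{-10}$ in $L^4$. The second term obeys the same bound in $L^{4/3}$. After smoothing, Bernstein's inequality gives $\|\partial_tc_r(\cdot,y)\|_4\lessapprox X\langle y\rangle^{-10}$. This proves the claim.

Put $\mathcal N_0=L^1_tL^2_x+L^{4/3}_{t,x}$ and
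$$
d=d_N=\|W(t_0)\|_2+\|F\|_{\mathcal N_0}+\int_IX^{3/2}\|W\|_4\,dt,\qquad w=\|W\|_{L^\infty_tL^2_x\cap L^4_{t,x}} .
$$
Minkowski's inequality gives $\sum_{N\ge N_0}N^{-2}d_N^2\lesssim\mathfrak D^2$. By (5.4) and $\operatorname{Re}W=-\Delta h_N$, it remains to prove
$$
w+N^{-15/16}\|W\|_{\mathcal M}\le C(K,\kappa)\,d. \tag{5.5}
$$

Split $W=q_1(D)W+q_2(D)W$, where $q_j$ has order zero and is supported in $|\xi_j|\ge|\xi|/2$. The two pieces are treated in the same way, so consider $V=q_1(D)W$.

Let $\mathcal A=\frac12(T_a+T_a^*)$. Since $a$ is real and has order one, Lemma 3.1 gives
$$
V_t=i\Delta V+iT_aV+F'=i\Delta V+i\mathcal AV+F'',\qquad \|F'\|_{\mathcal N_0}+\|F''\|_{\mathcal N_0}\lesssim d. \tag{5.6}
$$
As $\mathcal A$ is self-adjoint, $\|V\|^2_{L^\infty L^2}\lesssim d^2+dw$.

**Step 2: local smoothing.** Let $\beta=\|V\|_{L^\infty_{x_1}L^2_{t,x_2}}$, which is finite by Bernstein's inequality. We show that
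$$
N\beta^2\lesssim d^2+dw. \tag{5.7}
$$
Let $\ell\ge1$ be a constant to be chosen. For $\tau\in\mathbb R$ put $\omega(x_1)=\arctan(N(x_1-\tau)/\ell)$, and define the translation-invariant norm
$$
[f]^2=\sup_\tau\int_I\!\int\omega'|f|^2\,dx\,dt .
$$
The spectrum of $V$ lies in $\{|\xi_1|\ge N/8,\ |\xi|\le4N\}$. Convolution with reproducing kernels therefore gives, with absolute constants,
$$
N[V]\le C[\partial_1V],\qquad \beta^2\le C\ell[V]^2. \tag{5.8}
$$

Let $\Theta=-i(\omega\partial_1+\frac12\omega')$. By (5.6),
$$
\frac d{dt}\langle\Theta V,V\rangle=2\int\omega'|\partial_1V|^2-\frac12\int\omega'''|V|^2+\langle[\Theta,i\mathcal A]V,V\rangle+2\operatorname{Re}\langle\Theta V,F''\rangle,
$$
where
$$
[\Theta,i\mathcal A]=\omega[\partial_1,\mathcal A]+[\omega,\mathcal A]\partial_1+\tfrac12[\omega',\mathcal A].
$$
Integrate over $I$. The endpoint terms and the $F''$ term are $\lesssim N(d^2+dw)$. So is the term containing $\omega[\partial_1,\mathcal A]$, since $\|[\partial_1,\mathcal A]V\|_2\lessapprox NX\|V\|_4$ by (3.1).

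The coefficient of $\mathcal A$ is $\lesssim N^{3/2}\langle y\rangle^{-10}$, uniformly in time. Also
$$
\int|\omega(x_1)-\omega(x_1-y_1/N)|\,dx_1=\pi|y_1|/N,\qquad \int\omega'\,dx_1=\pi .
$$
Cauchy–Schwarz in $(t,x_2)$ therefore bounds the other two commutator terms by $C_KN^{3/2}\beta^2$. Finally, $|\omega'''|\le C(N/\ell)^2\omega'$. Taking the supremum over $\tau$ gives
$$
[\partial_1V]^2\le C(N/\ell)^2[V]^2+C_KN^{3/2}\beta^2+C_KN(d^2+dw).
$$
Choose $\ell$ to be a large absolute constant, and then $N_0(K)$ large. By (5.8), the first two terms on the right are absorbed, and (5.7) follows.

**Step 3: the variable part of the symbol.** Constants may now depend on $\kappa$. Write $a=a(0,\xi)+a_1$. Since $a$ is even in $p$,
$$
|\check a_1(p,y)|\lesssim N|p|^2\langle p\rangle^C\langle y\rangle^{-10}.
$$
Interpolating (5.1) with $\|p_L\|_\infty\lesssim K$ gives $\|p_L\|_{L^q_{x_1}L^\infty_{t,x_2}}\lesssim L^{-1/(16q)}$ for $2\le q<\infty$. This is summable in $L$. Hence the function
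$$
\rho(x_1)=\big(N\langle N\cdot\rangle^{-2}\big)*\sup_{t,x_2}|p|^2\langle p\rangle^C
$$
satisfies $\|\rho\|_{L^1\cap L^2}\lesssim1$.

For each $x_1$ we have $\|T_{a_1}V\|_{L^2_{t,x_2}}\lesssim N\rho(x_1)\beta$. Thus
$$
\|\rho^{-1/2}T_{a_1}V\|_{L^2_{t,x}}+\|T_{a_1}V\|_{L^2_{t,x}}\lesssim N\beta. \tag{5.9}
$$
(If $\rho\equiv0$, the term $T_{a_1}V$ is absent.) Equation (5.6) becomes
$$
V_t+i\varpi(D)V=iT_{a_1}V+F',\qquad \varpi(\xi)=|\xi|^2-\tfrac12S(\xi)^2|\xi|. \tag{5.10}
$$

**Step 4: free estimates.** Let $\mathcal U(t)=e^{-it\varpi(D)}\tilde q(D/N)$. Here $\tilde q$ is a fixed cutoff supported in $\{|\xi_1|\ge1/16,\ |\xi|\le8\}$, with $\tilde q(D/N)V=V$. On this support, $N^{-2}\varpi(N\xi)=|\xi|^2+O(N^{-1})$ in every $C^j$ norm.

For $N_0$ large, stationary phase shows that the kernel of $\mathcal U(t)$ is $O(\min(N^2,|t|^{-1}))$. Integration by parts shows that it is $O(N^2\langle Nx\rangle^{-10})$ when $|x|\ge CN|t|$. We draw three conclusions.

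(a) The Strichartz estimates [KeT] hold. That is, $\mathcal U$ maps $L^2$, and its Duhamel operator maps $\mathcal N_0$, boundedly into $L^\infty L^2\cap L^4_{t,x}$.

(b) We have $\|\mathcal U(t)f\|_{L^\infty_{x_1}L^2_{t,x_2}}\lesssim N^{-1/2}\|f\|_2$. Indeed, $|\partial_1\varpi|\gtrsim N$ on each of the two regions $\pm\xi_1\ge N/16$. Change variables from $\xi_1$ to $\varpi$ there and apply Plancherel's theorem.

(c) We have $\|\mathcal U(t-t')f\|_{\mathcal M}\lesssim(N\log N)^{1/2}\|f\|_2$ for $t'\in I$. Indeed, the supremum of the kernel over $|t|\le1$ and over the coordinate other than $x_j$ is
$$
\lesssim\min(N^2,N/|x_j|)\mathbf 1_{|x_j|\le CN}+N^2\langle Nx_j\rangle^{-10}.
$$
Its integral in $x_j$ is $O(N\log N)$, and the $TT^*$ argument applies.

**Step 5: proof of (5.5).** By the dual of (b),
$$
\Big\|\int\mathcal U(-t')\rho^{1/2}f(t')\,dt'\Big\|_2\lesssim N^{-1/2}\|f\|_{L^2_{t,x}} .
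$$
The Christ–Kiselev lemma [CK] says that an integral operator bounded from $L^{q}_t$ to $L^{\tilde q}_t$, with Banach space values and $q<\tilde q$, stays bounded when restricted to $t'<t$. Combined with (a), it shows that the Duhamel integral of $\rho^{1/2}f$ is $\lesssim N^{-1/2}\|f\|_{L^2_{t,x}}$ in $L^\infty L^2\cap L^4_{t,x}$.

Apply this to (5.10), using (5.9) and (5.7), and add the two directional pieces. We get $w\lesssim d+(d^2+dw)^{1/2}$. Hence $w\lesssim d$, and $\|T_{a_1}V\|_{L^2_{t,x}}\lesssim N^{1/2}d$.

For the maximal estimate, divide $I$ into $O(N^{1/2})$ intervals $I_i=[t_i,t_{i+1}]$ of length at most $N^{-1/2}$. By (c) and Duhamel's formula on each interval,
$$
\|V\|_{\mathcal M}^2\lesssim N\log N\sum_i\Big(\|V(t_i)\|_2^2+\|\tilde q(D/N)(iT_{a_1}V+F')\|^2_{L^1(I_i;L^2)}\Big).
$$
The contributions to the sum are bounded as follows.

* The data contribute $O(N^{1/2}d^2)$.
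* The term $T_{a_1}V$ contributes $O(N^{-1/2}\cdot Nd^2)$, by Cauchy–Schwarz in time.
* The $L^1L^2$ part of $F'$ contributes $O(d^2)$.
* The $L^{4/3}$ part contributes $O((N^{1/2}N^{-1/8}d)^2)$, by Bernstein's and Hölder's inequalities.

Therefore $\|V\|_{\mathcal M}\lesssim N^{7/8}(\log N)^{1/2}d$. This proves (5.5). $\square$

## 6. Proof of Theorem 1

The system is invariant under $(\eta,u)(t)\mapsto(\eta,-u)(-t)$, so we consider positive times.

### 6.1 A priori bounds

**Proposition 6.1.** *Every smooth solution of (2.2) on $[0,T_*]$ satisfies*
$$
\|U\|_{\mathcal S^m([0,T_*])}\le C_m\big(1+\|U(0)\|_{\mathcal E^m}\big),\qquad m=0,1,2,\dots \tag{6.1}
$$
*Moreover, (5.1) holds with some $\kappa=\kappa_*$ on every subinterval of length at most some $T_0>0$. The constants $C_m,\kappa_*,T_0$ depend on the solution only through $T_*$ and a bound for $\|U(0)\|_{\mathcal E^0}$.*

*Proof.* Take $K$ from Lemma 2.2, and let $I=[t_0,t_0+T]\subset[0,T_*]$ with $T\le1$. For $|\alpha|=m+1$, the pair $\mathbf h=\partial^\alpha U$ solves (5.2). Its source is $-S$ applied to the pair in Proposition 4.2 for the state $SU$, plus $(0,-g\partial^\alpha\eta)$.

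Choose $\varepsilon>0$ with $\theta_m+\varepsilon<1$. Hölder's inequality gives, for some $\delta=\delta(m)>0$,
$$
\|f\|_{\mathcal N}\lesssim\|X^{2+\varepsilon}X_m\|_{L^1}+\|X^{1+\theta_m+\varepsilon}X_m\|_{L^{4/3}}\lesssim T^\delta(1+\|X\|_{L^4})^3\|X_m\|_{L^4}. \tag{6.2}
$$
Note also that $X_m\lesssim1+\sum_{|\alpha|=m+1}\|\partial^\alpha U\|_{\mathcal B^{-1}}$.

Let $\kappa(T)$ be the best constant in (5.1). It is continuous in $T$ because $U$ is smooth. Bernstein's inequality in one variable and $\|\eta_t\|_2\le K$ give
$$
\|P_L\nabla\eta\|_{\mathcal M}\le C_0K(L^{-1/2}+TL^{3/2}), \tag{6.3}
$$
where $C_0$ is absolute. Fix $\kappa_*=4C_0K$.

Assume, as a bootstrap hypothesis, that $\kappa(T)\le\kappa_*$ and $\|X\|_{L^4(I)}\le\Lambda$. If $T$ is small in terms of $K$ and $\Lambda$, then (5.3) and (6.2) with $m=0$ give
$$
\|X\|_{L^4(I)}+\sup_{L\ge N_0}L^{1/16}\|P_L\nabla\eta\|_{\mathcal M}\le C_*(K).
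$$
The constant $C_*$ does not depend on $\Lambda$. Choose $\Lambda=2C_*$, and choose $L_0\ge N_0$ with $C_*L_0^{-1/32}\le\kappa_*/2$. Require also $TL_0^2\le1$.

The last display controls $L\ge L_0$, and (6.3) controls $L<L_0$. Together they give $\kappa(T)\le\kappa_*/2$ and $\|X\|_{L^4}\le\Lambda/2$. By continuity, these bounds hold for all $T\le T_0(K)$.

For general $m$, (5.3) and (6.2) now give $\|U\|_{\mathcal S^m(I)}\lesssim1+\|U(t_0)\|_{\mathcal E^m}$ on intervals whose length depends only on $K$ and $m$. Iterating proves (6.1). $\square$

### 6.2 Stability

Define the defect of $U$ in (1.2) by
$$
\mathcal D(U)=\big(\eta_t-u+R_\eta u,\ u_t+\Delta^2\eta+g\eta+\operatorname{div}J(U)\big).
$$
Let $U_1$ be a smooth solution of any system (2.2) on $[0,T]$. Let $U_2\in\mathcal S^0([0,T])$ have $\mathcal D(U_2)\in L^1\mathcal E^{-1}$. Suppose both $\mathcal S^0$ norms are at most $\Lambda$. We claim that
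$$
\|U_1-U_2\|_{\mathcal S^{-1}}\le C(\Lambda,T)\big(\|U_1(0)-U_2(0)\|_{\mathcal E^{-1}}+\|\mathcal D(U_1)-\mathcal D(U_2)\|_{L^1\mathcal E^{-1}}\big). \tag{6.4}
$$

Indeed, $\mathbf h=U_1-U_2$ solves (5.2) with $\mathcal R=R_{\eta_1}$. The source consists of the difference of the defects, the term $(0,-gh)$, and minus the pair in Proposition 4.3. Take $X$ as in that proposition. On an interval $I$ with $|I|\le1$, the last two terms have $\mathcal N$ norm
$$
\lesssim|I|^{1/8}\|X\|_{L^4}^{3/2}\|\mathbf h\|_{\mathcal S^{-1}(I)} .
$$
Proposition 6.1 supplies (5.1) for $U_1$. Apply (5.3) on sufficiently short intervals, absorb this term, and iterate. No maximal function bound is needed for $U_2$.

### 6.3 Smooth data

Let $U_0$ be smooth, and let $U^{(n)}$ solve (2.2) with $S=\vartheta(D/n)$ and data $U_0$. By (6.1), this sequence is bounded in every $\mathcal S^m([0,T])$.

The map $U\mapsto(\psi,J)$ is Lipschitz on bounded sets in high norms, so $\|\mathcal D(U^{(n)})\|_{L^1\mathcal E^{-1}}=O(1/n)$. By (6.4) and interpolation, the sequence converges in every $\mathcal S^m([0,T])$, for every $T$. The limit is a global smooth solution of (1.2). Smoothness in time follows from the equation.

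### 6.4 General data

We use the frequency envelope argument; see [ABITZ] for an abstract version. Let $U_0\in\mathcal E^s$ with $s\ge0$, and fix an integer $m>s$. Let $U^L$ be the smooth solution with data $P_{\le L}U_0$. The sequence
$$
c_L=L^{s-m}+\sum_{N\le L}(N/L)^{m-s}N^s\|P_NU_0\|_{\mathcal E^0}
$$
lies in $\ell^2$ and depends continuously, in $\ell^2$, on $U_0\in\mathcal E^s$.

For $L\ge2$ put $\delta^L=U^L-U^{L/2}$. By (6.4) and (6.1),
$$
\|\delta^L\|_{\mathcal S^{-1}}\lesssim L^{-1-s}c_L,\qquad \|\delta^L\|_{\mathcal S^m}\lesssim L^{m-s}c_L .
$$
Hence $\|P_N\delta^L\|_{\mathcal S^s}\lesssim\min\{(N/L)^{1+s},(L/N)^{m-s}\}c_L$.

Minkowski's inequality gives $\|V\|_{\mathcal S^s}^2\lesssim\sum_N\|P_NV\|_{\mathcal S^s}^2$ for any $V$. By Schur's test, $U^L$ converges in $\mathcal S^s$ to some $U$, with
$$
\|U-U^L\|_{\mathcal S^s}^2\lesssim\sum_{L'>L}c_{L'}^2. \tag{6.5}
$$

*Existence.* Along a subsequence, $U^L(t)\to U(t)$ in $\mathcal B^0$ for almost every $t$. The bounds $\|\psi\|_2\le\|u\|_2$ and $\|J\|_1\le\|u\|_2^2$ allow us to pass to the limit in (1.2) by dominated convergence.

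*Uniqueness and Lipschitz dependence.* If $U'\in\mathcal S^0$ is any solution with data $U_0$, then (6.4) gives $U^L\to U'$ in $\mathcal S^{-1}$. So $U'=U$. Passing to the limit in (6.4) for two approximating sequences proves part 3.

*Continuity.* For fixed $L$, the map $U_0\mapsto U^L\in\mathcal S^s$ is continuous, by interpolation between (6.4) and (6.1). By (6.5), these maps converge uniformly on compact subsets of $\mathcal E^s$. This proves part 2.

*Energy.* The functional $H$ is continuous on $\mathcal B^0$, and $0\le H(U)\le C\|U\|_{\mathcal E^0}^2$. By part 2 and dominated convergence, $U_0\mapsto\int_0^1H(U(t))\,dt$ is continuous on $\mathcal E^0$. It equals $H$ on smooth data, and hence on $\mathcal B^0$. It is therefore the required extension, and its conservation follows by density. $\blacksquare$

## 7. Proof of Theorem 2

Now let $\Pi=\mathbb T^2\times(-\infty,0)$. For $\eta\in H^2(\mathbb T^2)$, let $\mathcal H_\eta$ consist of the $\phi\in L^2_{\rm loc}(\overline\Pi)$ whose physical gradient $v(\phi)=(\nabla\phi-p\phi_z,\phi_z)$ lies in $L^2(\Pi)$. It is a Hilbert space for
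$$
\mathbf a(\phi,\chi)=\int_\Pi v(\phi)\cdot v(\chi)+\int_{z=0}\phi\chi .
$$
We solve (1.3) in this space. This defines $\psi$, $J$ and $H$ for all $U\in H^2\times L^2$, and agrees with the earlier definition when $p$ is bounded.

The space $C_c^\infty(\overline\Pi)$ is dense in $\mathcal H_\eta$. To see this, first truncate $\phi$ so that it is bounded. Next cut it off at depth $\Lambda$; the error from differentiating the cutoff is $O(\Lambda^{-1/2}\|\phi\|_\infty\|\langle p\rangle\|_2)$. Then mollify one-sidedly in $z$, which commutes with $\phi\mapsto v(\phi)$. Now $\phi_z$ is bounded, so $\nabla\phi\in L^2$, and mollification in $x$ converges in $\mathcal H_\eta$.

**Claim.** *If smooth states $U^n$ converge weakly to $U$ in $H^2\times L^2$, then $\psi^n\to\psi$ in $L^2$ and $J(U^n)\to J(U)$ in $L^1$.*

We have $p^n\to p$ in $L^2$ and $\|v^n\|_2^2+\|\psi^n\|_2^2\le\|u^n\|_2^2$. Along a subsequence, $\phi^n$ converges weakly in $L^2_{\rm loc}$ to some $\phi\in\mathcal H_\eta$, and $v^n\rightharpoonup v(\phi)$. Estimate (2.3) also holds on $\mathbb T^2$, so the traces converge strongly in $L^2$.

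Pass to the limit in (1.3) for $\chi\in C_c^\infty(\overline\Pi)$. By density, $\phi=E_\eta u$, so the whole sequence converges. Finally,
$$
\|v^n\|_2^2=\langle u^n,\psi^n\rangle-\|\psi^n\|_2^2\longrightarrow\langle u,\psi\rangle-\|\psi\|_2^2=\|v\|_2^2 .
$$
Thus $v^n\to v$ strongly, which proves the claim.

Lemma 2.2 holds on $\mathbb T^2$ with the same proof. Let $U^{(n)}$ solve (2.2) with $S=S_n=\vartheta(D/n)$ and data $S_nU_0$. On bounded time intervals, $U^{(n)}$ is bounded in $H^2\times L^2$ and $\partial_tU^{(n)}$ is bounded in $L^2\times H^{-3}$.

By the Arzelà–Ascoli theorem, a subsequence converges weakly at every time to a weakly continuous $U$. Apply the claim to $S_nU^{(n)}(t)$ and use dominated convergence to obtain (1.2). The claim also gives $H_{S_n}(S_nU_0)\to H(U_0)$. The energy inequality then follows from weak lower semicontinuity of the norms. $\blacksquare$
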